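\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\Wr}{\operatorname{Wr}}

\title{Sharp uniqueness for the KdV hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

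\begin{abstract}
For every equation of the KdV hierarchy, weak solutions are unique in $L^\infty_tH^s$ if and only if $s>-\frac34$. Uniqueness requires no decay at infinity. It fails in $C_tH^{-3/4}$, on the line and on the circle, for every initial datum in $L^2$. The proof combines
\begin{enumerate}
\item a smoothing estimate for integrable forcing terms, which takes us from weak solutions of the KdV hierarchy to weak solutions of the Gardner hierarchy,
\item a Liouville argument for the Lax pair,
\item convex integration with fast wave packets.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Korteweg-de Vries (KdV) equation
\[ u_t+u_{xxx}-6uu_x=0 \]
is the case $N=1$ of the KdV hierarchy
\begin{equation}\label{eq:kdv} u_t=\partial P_N(u),\qquad \partial=\partial_x . \end{equation}
Here $P_N$ is the variational derivative of the $N$th KdV Hamiltonian. It is the differential polynomial without constant term determined by the Lenard recursion
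\begin{equation}\label{eq:lenard} P_{-1}=\tfrac12,\qquad \partial P_{j+1}=(-\partial^3+4u\partial+2u_x)P_j . \end{equation}
Since $P_N$ contains the square of $u^{(N-1)}$, we call a real valued distributional solution of \eqref{eq:kdv} a \emph{weak solution} on $[0,T]$ if
\begin{equation}\label{eq:weak} u\in L^\infty((0,T);H^{-1}_\loc(\R))\cap L^2((0,T);H^{N-1}_\loc(\R)). \end{equation}
All terms of the equation, and the trace $u(0)$, are defined under this condition (Subsection \ref{sub:calculus}). We ask when $u(0)$ determines $u$.

For the KdV equation itself, Kenig, Ponce and Vega \cite{KPV96} proved local well-posedness in $H^s(\R)$, $s>-\frac34$, with uniqueness in an auxiliary space. The flow extends continuously to $H^{-1}$ by Kappeler and Topalov \cite{KT} on the circle and by Killip and Vi\c{s}an \cite{KV} on the line. On the line its orbits are weak solutions, see also Buckmaster and Koch \cite{BK}. Weak solutions are unique at the $L^2$ level by Zhou \cite{Zhou} on the line and by Babin, Ilyin and Titi \cite{BIT} on the circle, and in $L^\infty_{t,x}$ by Chapouto, Killip and Vi\c{s}an \cite{CKV}. Killip, Murphy and Vi\c{s}an \cite{KMV} recorded the uniqueness of distributional solutions in $C_tH^{-1}(\R)$ as an open question. They introduced a different notion, Green solutions, whose uniqueness in $C_tH^{-1}(\R)$ was recently proved by Ouyang \cite{Ouyang}. In the opposite direction, Christ \cite{Christ} and Gismondi, Ma, Pathak and Radu \cite{GMPR} found nonzero periodic solutions with zero data. They do not obtain $u^2$ as an integrable function, and they interpret the nonlinearity in a generalized sense.

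For the higher equations, Bringmann, Killip and Vi\c{s}an \cite{BKV} extended the fifth order flow to $H^{-1}(\R)$, and Kato and Tsugawa \cite{KaTs} proved its unconditional well-posedness in $H^1$ on the circle. Luki\'c and Young \cite{LY} proved uniqueness of classical solutions for a class of reflectionless data. The work closest to ours is that of Klaus, Koch and Liu \cite{KKL}. By their Theorem 1.1, for all $N\ge1$ and $u_0\in L^2(\R)$ there is exactly one weak solution in $L^\infty_tL^2(\R)$ which satisfies, on bounded time intervals $I$,
\begin{equation}\label{eq:decay} \lim_{x_0\to\pm\infty}\|u^{(N-1)}\|_{L^2(I\times(x_0-1,x_0+1))}=0 . \end{equation}
Moreover the solution map extends to a continuous map from $H^{-1}(\R)$ to $C(\R;H^{-1})$, whose values are weak solutions obeying \eqref{eq:decay} and a Kato smoothing estimate. As they point out, the $L^2$ hypothesis for uniqueness does not match the $H^{-1}$ regularity of the rest of the theorem.

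\bigskip

One would like to replace $L^2$ by $H^{-1}$. We show that this is impossible and find the exact range. Let $H^s_\ul$ be the space with norm $\sup_{x_0}\|f\|_{H^s(x_0-1,x_0+1)}$, and define $L^p_\ul$ in the same way. Let $\X$ be $\R$ or $\mathbb S^1=\R/\Z$. We regard functions on $\mathbb S^1$ as periodic functions.

\begin{theorem}\label{th:main}
Let $N\ge1$ and $T>0$.

A) Let $s>-\frac34$. Two weak solutions of \eqref{eq:kdv} in $L^\infty((0,T);H^s_\ul)$ with the same initial datum coincide.

B) For every $u_0\in L^2(\X)$ there are infinitely many weak solutions $u\in C([0,T];H^{-3/4}(\X))$ of \eqref{eq:kdv} with $u(0)=u_0$. If $\X=\R$ they can be chosen to satisfy \eqref{eq:decay}.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $-\frac34<s\le0$ and $u_0\in H^s(\R)$. The solution constructed in \cite{KKL} lies in $L^\infty((0,T);H^s(\R))$, and it is the only weak solution in this space with datum $u_0$. In particular \eqref{eq:decay} holds automatically.
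\end{corollary}

Part A gives unconditional uniqueness in $L^\infty_tH^{N-1}_\ul$ for every $N$. It therefore contains the uniqueness statements for \eqref{eq:kdv} in \cite{Zhou,BIT,CKV,KaTs} and \cite[Theorem 1.1]{KKL}. Part B answers the question from \cite{KMV} in the negative. Combined with \cite{Ouyang}, it also shows that a weak solution of KdV need not be a Green solution. We prove part B only for data in $L^2$, which suffices for sharpness.

Why is the threshold $-\frac34$ for every $N$? Here is the heuristic. Consider a wave packet of frequency $\nu$ in a primitive of $u$. It stays coherent over a unit distance if its width is at least $\nu^{-1/2}$. Its contribution to the nonlinearity exceeds the force needed to create and to remove it once its amplitude exceeds one. A packet of this width and amplitude has norm about one in $H^{1/4}$.

The main points of the proof are the following.
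\begin{enumerate}
\item Following \cite{KKL}, we pass to the Gardner hierarchy by mollifying and inverting the Miura map. Klaus, Koch and Liu isolated the cubic terms which obstruct this step. They control them when the Gardner variable is bounded, as it is for $s>-\frac12$. We show that these terms are integrable for $s>-\frac34$. The situation resembles Onsager's problem \cite{CET}. We use the linear estimates of \cite{KPV91} and frequency dependent time intervals as in \cite{KTz}.
\item We replace commuting flows by Liouville's theorem in the spectral parameter. This step is modelled on Bennewitz' proof of the Borg-Marchenko theorem \cite{Ben}. For classical solutions the evolution of Weyl solutions has been used in \cite{Ryb,LY}.
\item Part B uses convex integration \cite{DLS} with temporal correctors \cite{BV,CL}. To reach the endpoint we let many frequencies share one force, as in a Riesz product.
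\end{enumerate}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We deduce the theorem from five propositions, which are proved in the later sections. We write
\[ n=2N+1,\qquad \Lambda=(-1)^N\partial^n,\qquad F(u)=P_N(u)-(-1)^Nu^{(2N)} . \]
Fix an even function $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\int\varphi=1$. For $0<\eps\le1$ let $\varphi_\eps=\eps^{-1}\varphi(\cdot/\eps)$ and $f^\eps=\varphi_\eps*f$. The inhomogeneous Littlewood-Paley decomposition in $x$ is $f=\sum f_\nu$, $\nu=1,2,4,\dots$.

\subsection{The cubic terms}

In part A we may assume $s=-\frac34+\delta$ with $0<\delta<\frac14$. Throughout its proof $u$ is a weak solution with $\|u(t)\|_{H^s_\ul}\le K$ on $[0,T]$, and implicit constants may depend on $N$, $s$ and $K$. For $k\in\Z$ let
\[ \omega_k(t)=1+\|u(t)\|^2_{H^{N-1}(k-6,k+6)},\qquad \omega=\omega_0,\qquad \bar\omega=1+\int_0^T\omega\,dt . \]
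Let $W$ be the primitive of $u$ with $\int W\varphi\,dx=0$. Let $V=\chi W$, where $\chi\in C_c^\infty(-6,6)$ equals $1$ on $[-5,5]$. Then
\begin{equation}\label{eq:V} \|V(t)\|_{H^{1/4+\delta}}\lesssim1,\qquad \|V(t)\|_{H^N}^2\lesssim\omega(t). \end{equation}
These bounds alone do not make $V(V^{(N)})^2$ integrable, so the next estimate has to use the equation.

\begin{proposition}\label{prop:cubic}
Let $0\le j_i\le N$ and $j_1+j_2+j_3=2N$. For all $y\in\R^3$ and all dyadic $\lambda\ge1$
\[ \int_0^T\!\!\int_{-6}^6\prod_{i=1}^3\big|V^{(j_i)}_{>\lambda}(t,x-y_i)\big|\,dx\,dt\lesssim\lambda^{-\delta/2}\,\bar\omega . \]
\end{proposition}

\subsection{Miura map and Lax pair}

The Lax pair of \eqref{eq:kdv} is
\begin{equation}\label{eq:lax}
\psi''=(u-E)\psi,\qquad \psi_t=A\psi'-\tfrac12A'\psi,\qquad A=2\sum_{j=-1}^{N-1}(4E)^{N-1-j}P_j(u).
\end{equation}
Let $\cS(t,E)$ be the two dimensional space of $H^1_\loc$ solutions of the first equation at time $t$. We say that $\psi$ \emph{solves the Lax pair} if $\psi(t)\in\cS(t,E)$ for all $t$ and if, for every $\phi\in C_c^\infty(-1,1)$, the function $\int\psi\phi\,dx$ is absolutely continuous on $[0,T]$ with
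\begin{equation}\label{eq:laxweak} \frac d{dt}\int\psi\phi\,dx=\big\langle A,\tfrac32\phi\psi'+\tfrac12\phi'\psi\big\rangle . \end{equation}
If $E=-\kappa^2$ and $\psi'/\psi=\kappa+w$, the first equation becomes the modified Miura map
\begin{equation}\label{eq:miura} u=w'+2\kappa w+w^2 . \end{equation}
We substitute \eqref{eq:miura} into $A$ and define the differential polynomial
\begin{equation}\label{eq:G} G_N(w,\kappa)=(\kappa+w)A-\tfrac12A'-\kappa(4E)^N . \end{equation}
The $N$th Gardner equation is $w_t=\partial G_N(w,\kappa)$. We need it for complex $\kappa$.

\begin{proposition}\label{prop:miura}
Let $0<\eta<1$. If $\kappa_0=\kappa_0(\eta,K)$ is large, then for
\[ \kappa\in\Sigma:=\{\kappa\in\C:|\kappa|\ge\kappa_0,\ |\real\kappa|\ge\eta|\kappa|\} \]
and $\|u\|_{H^{-1}_\ul}\le K$ there is a solution $w=w(\kappa,u)$ of \eqref{eq:miura} such that $u\mapsto w$ is Lipschitz from $H^{-1}_\ul$ to $L^2_\ul$ and
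\begin{gather}
\|w\|_{L^2_\ul}\lesssim1,\qquad \|w\|_{H^N(-3,3)}\lesssim1+\|u\|_{H^{N-1}(-4,4)},\label{eq:wbound}\\
|\langle G_N(w,\kappa),\varphi\rangle|\lesssim1+\|u\|^2_{H^{N-1}(-4,4)} .\label{eq:Gbound}
\end{gather}
The constants depend on $\eta$, but not on $\kappa\in\Sigma$.
\end{proposition}

For our weak solution let $w(t)=w(\kappa,u(t))$. Define $\Omega$ and $\psi$ by
\begin{equation}\label{eq:psi}
\begin{gathered}
\Omega_x=w,\qquad \int\Omega(t)\varphi\,dx=\int_0^t\langle G_N(w,\kappa),\varphi\rangle\,dt',\\
\psi(t,x;\kappa)=\exp\big(\kappa x+\kappa(4E)^Nt+\Omega(t,x)\big).
\end{gathered}
\end{equation}
Then $\psi(0,\cdot\,;\kappa)$ depends only on $u(0)$ and $\kappa$. By \eqref{eq:wbound} and \eqref{eq:Gbound},
\begin{equation}\label{eq:Omega} |\Omega|\lesssim\bar\omega\quad\text{on }[0,T]\times[-1,1],\text{ uniformly in }\kappa\in\Sigma . \end{equation}
Proposition \ref{prop:cubic} is used to prove the following.

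\begin{proposition}\label{prop:gardner}
For $\kappa\in\Sigma$ the function $w\in C([0,T];L^2_\loc)$ satisfies $w_t=\partial G_N(w,\kappa)$ in the sense of distributions, and $\psi$ solves the Lax pair with $E=-\kappa^2$.
\end{proposition}

These solutions are available only for $E$ away from the positive real axis. The evolution which they obey extends to all $E$. We denote the Wronskian by $\Wr(y,\tilde y)=y\tilde y'-y'\tilde y$.

\begin{proposition}\label{prop:transport}
There is a basis $y_1,y_2$ of $\cS(0,E)$ with $\Wr(y_1,y_2)=1$, depending only on $u(0)$ and $E$, and for $\rho\ge1$, $|E|<\rho$ there are linear maps $\cT_\rho(t,E):\cS(0,E)\to\cS(t,E)$ with the following properties.
\begin{enumerate}
\item Every solution of the Lax pair satisfies $\psi(t)=\cT_\rho(t,E)\psi(0)$.
\item For $|x|\le1$ the functions $E\mapsto(\cT_\rho(t,E)y_j)(x)$ are holomorphic and bounded by $\exp(C\bar\omega\rho^p)$, where $p\ge1$ depends only on $N$.
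\end{enumerate}
\end{proposition}

\subsection{Uniqueness of weak solutions}

\begin{proof}[Proof of Theorem \ref{th:main} A]
Let $u_1,u_2$ be the two solutions. We fix $\eta$ so small that $\{-\kappa^2:\kappa\in\Sigma\}$ contains all large $E$ outside an open sector of opening less than $\pi/p$ around the positive real axis. Let $\psi_i^\pm$ and $w_i^\pm$ belong to $u_i$ and $\pm\kappa$. Then
\begin{equation}\label{eq:wr} \Wr(\psi_i^+,\psi_i^-)=-\psi_i^+\psi_i^-(2\kappa+w_i^+-w_i^-). \end{equation}
The left hand side does not depend on $x$. We divide by $\psi_i^+\psi_i^-$ and integrate over $(0,1)$. By \eqref{eq:wbound} and \eqref{eq:Omega} there is $c>0$ such that $|\Wr(\psi_i^+,\psi_i^-)|\ge c|\kappa|$ for all $t$ and all large $\kappa\in\Sigma$.

Fix $t\in[0,T]$ and $|x|\le1$. Let $\cT^i$ be the map $\cT_\rho(t,E)$ for $u_i$, and let
\[ \Phi_\rho(E)=(\cT^1y_1)(x)\,(\cT^2y_2)(x)-(\cT^1y_2)(x)\,(\cT^2y_1)(x),\qquad |E|<\rho . \]
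This expression is bilinear and antisymmetric in $y_1,y_2$. Since $\psi_1^\pm(0)=\psi_2^\pm(0)$, Propositions \ref{prop:gardner} and \ref{prop:transport} give
\begin{equation}\label{eq:Phi} \Phi_\rho(-\kappa^2)=\frac{(\psi_1^+\psi_2^--\psi_1^-\psi_2^+)(t,x)}{\Wr(\psi_1^+(0),\psi_1^-(0))} \end{equation}
for large $\kappa\in\Sigma$ with $|\kappa|^2<\rho$. The right hand side is independent of $\rho$. Hence the $\Phi_\rho$ with large $\rho$ are restrictions of a single entire function $\Phi$, which has order at most $p$.

The large exponentials of \eqref{eq:psi} cancel in the numerator of \eqref{eq:Phi}. Thus $\Phi(-\kappa^2)=O(|\kappa|^{-1})$ on $\Sigma$ by \eqref{eq:Omega}. By the Phragm\'en-Lindel\"of principle $\Phi$ is also bounded in the remaining sector. So $\Phi$ is constant, and the constant is $0$.

We conclude that $\psi_1^+/\psi_1^-=\psi_2^+/\psi_2^-$ on $[0,T]\times[-1,1]$ for a large $\kappa\in\Sigma$. Taking logarithmic derivatives we get $w_1^+-w_1^-=w_2^+-w_2^-$. By \eqref{eq:wr} the quotient of $\psi_1^+\psi_1^-$ and $\psi_2^+\psi_2^-$ is then independent of $x$, so that $w_1^++w_1^-=w_2^++w_2^-$. Therefore $w_1^+=w_2^+$, and $u_1=u_2$ for $|x|<1$ by \eqref{eq:miura}. The hypotheses are translation invariant, so $u_1=u_2$ everywhere.
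\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $-1\le s\le0$ Schwartz solutions satisfy $\|u(t)\|_{H^s}\le C(\|u(0)\|_{H^s})$, see \cite{KVZ,KoTa}. This bound follows from the conservation of the transmission coefficient, so it holds for every $N$. The solution of \cite{KKL} is the limit in $C_tH^{-1}$ of Schwartz solutions whose data converge to $u_0$ in $H^s$. Hence it is bounded in $H^s$, and part A applies.
\end{proof}

\subsection{Nonuniqueness in \texorpdfstring{$H^{-3/4}$}{H(-3/4)}}

In this subsection and in Section \ref{sec:packets}, $W$ is a smooth real function and
\[ \cR(W)=W_t-P_N(W_x). \]
We call $W$ a \emph{subsolution} if $\cR(W)>0$. The following proposition trades the residual $\cR$ for high frequency waves.

\begin{proposition}\label{prop:box}
Let $Q$ be a bounded open rectangle, let $W$ be smooth near $\overline Q$, and let $\cR(W)\ge\rho>0$ on $Q$. For every $\eps>0$ there is $U\in C_c^\infty(Q)$ such that $\cR(W+U)>0$ on $Q$ and
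\[ \|U\|_{L^\infty_tH^{1/4}}\le\eps,\qquad C^{-1}\rho|Q|\le\|U^{(N)}\|^2_{L^2(Q)}\le C\rho|Q| . \]
The constant $C$ depends only on $N$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main} B]
{\bf Step 1: A subsolution.} On the line let $g=((u_0^2+\sech)*\sech)^{1/2}$, which lies in $L^2$ and tends to $0$ at infinity. On the circle let $g=2+\cos2\pi x$. In both cases $g$ is positive, bounded and not constant, $|g^{(j)}|\lesssim g$, and $\|u_0\|_{L^2(x-1,x+1)}\lesssim g(x)$. Let $W_0$ be a primitive of $u_0$. Let $\vartheta=1/(4N+5)$, $B\ge1$ and
\[ W(t)=W_0^{\eps(t)}+Bt^\vartheta g,\qquad \eps(t)=t^{2\vartheta}. \]
By the Cauchy-Schwarz inequality $|\partial_\eps W_0^\eps|\lesssim\eps^{-1/2}g$, and $|\partial^jW|\lesssim\eps^{-j}g$ for $j\ge1$ as long as $Bt^\vartheta\le1$. Hence $|P_N(W_x)|\lesssim\eps^{-2N-2}g=t^{\vartheta-1}g$ and
\[ \cR(W)=(B\vartheta+O(1))\,t^{\vartheta-1}g \]
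with $O(1)$ independent of $B$. Choose $B_0$ large, and then $T_0\le T$ with $2B_0T_0^\vartheta\le1$. For $B_0\le B\le2B_0$ the function $W$ is a subsolution on $(0,T_0]\times\R$, and $W_x\in C([0,T_0];L^2(\X))$ has initial value $u_0$. On the strips $S_k=(0,T_0)\times(k,k+1)$
\[ \int_{S_k}\cR(W)+|W^{(N)}|^2\,dx\,dt\lesssim g(k). \]

\noindent{\bf Step 2: The iteration.} Fix $k$ and let $m=\int_{S_k}\cR(W)$. Choose finitely many disjoint rectangles $Q_i\Subset S_k$ such that $\rho_i=\inf_{Q_i}\cR(W)$ satisfies $\sum\rho_i|Q_i|\ge m/2$. We apply Proposition \ref{prop:box} to each $Q_i$ and let $U$ be the sum of the perturbations. Then $W+U$ is a subsolution and $\|U^{(N)}\|_{L^2}^2\sim m$. As $\eps\to0$, $U$ tends to $0$ in $L^\infty_tH^{1/4}$, and hence in $L^2_tH^{N-1/4}$. By Lemma \ref{lem:structure} and \eqref{eq:multi} with $r=N-\frac14$,
\[ \int_{S_k}\cR(W+U)=m-n\|U^{(N)}\|^2_{L^2}+o(1)\le(1-c)m \]
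for small $\eps$, where $c=c(N)>0$.

Repeating this we obtain $U_{j,k}\in C_c^\infty(S_k)$, $j\ge0$, with
\[ \|U_{j,k}\|_{L^\infty_tH^{1/4}}\le2^{-j-|k|},\qquad \|U_{j,k}^{(N)}\|^2_{L^2}\lesssim(1-c)^jg(k), \]
such that the residuals tend to $0$ in $L^1(S_k)$. On the circle we do this for $k=0$ only and extend periodically.

\noindent{\bf Step 3: The limit.} The sum $U=\sum_{j,k}U_{j,k}$ converges in $C([0,T_0];H^{1/4}(\X))$ and in $L^2((0,T_0);H^N_\loc)$, and it vanishes at $t=0$ and $t=T_0$. By Subsection \ref{sub:calculus} we may pass to the limit in $\cR$. Thus $u=(W+U)_x$ is a weak solution on $[0,T_0]$ with $u(0)=u_0$. On the line it satisfies \eqref{eq:decay}, since $g(k)\to0$.

Its final value $u_0^{\eps(T_0)}+BT_0^\vartheta g'$ lies in $H^\infty(\X)$. For such data there is a global solution in $C_tH^{N-1}(\X)$ by \cite{KKL}, and we use it to continue $u$ to $[0,T]$. Different values of $B$ give different solutions.
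\end{proof}

\subsection{Outline of the text}
Section \ref{sec:structure} collects algebraic facts and product estimates. Section \ref{sec:miura} proves Propositions \ref{prop:miura} and \ref{prop:transport}. Proposition \ref{prop:cubic} is proved in Section \ref{sec:smoothing}, Proposition \ref{prop:gardner} in Section \ref{sec:gardner}, and Proposition \ref{prop:box} in Section \ref{sec:packets}.

\section{The KdV and the Gardner hierarchy}\label{sec:structure}

\subsection{Structure of the equations}

We give $V^{(j)}$ and $w^{(j)}$ the \emph{weight} $j+1$. It is classical (see \cite{Dickey} or \cite[Section 3]{KKL}) that $P_N(V')$ is a differential polynomial of weight $2N+2$. Thus a monomial of $P_N$ with $k$ factors carries $2N+2-2k$ derivatives of $u=V'$, that is, $2N+2-k$ derivatives of $V$. We will use the Leibniz rule in the form
\begin{equation}\label{eq:leibniz} g\,\partial^mf=\sum_{j=0}^m(-1)^{m-j}\binom mj\partial^j\big(f\,\partial^{m-j}g\big). \end{equation}

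\begin{lemma}\label{lem:structure}
The quadratic part of $P_N$ is
\[ Q_N(u)=\sum_{j=0}^{N-1}c_j\,\partial^j\big(u^{(N-1)}u^{(N-1-j)}\big),\qquad\text{with } c_0=n . \]
\end{lemma}

\begin{proof}
The form follows from \eqref{eq:leibniz} with $f=u^{(N-1)}$. By \eqref{eq:lenard},
\[ \partial Q_N=-\partial^3Q_{N-1}+(-1)^{N-1}\big(4uu^{(2N-1)}+2u'u^{(2N-2)}\big). \]
For a test function $u$ we multiply by $-x$ and integrate by parts. This gives $\int Q_N\,dx=\big(2(2N-1)-(2N-3)\big)\|u^{(N-1)}\|_{L^2}^2$.
\end{proof}

The next lemma is in \cite[Section 3]{KKL}. We include a proof from our definition \eqref{eq:G}.

\begin{lemma}\label{lem:G}
With $u$ given by \eqref{eq:miura},
\begin{equation}\label{eq:intertwine} (\partial+2\kappa+2w)\,\partial G_N(w,\kappa)=\partial P_N(u). \end{equation}
Moreover $G_N$ is a linear combination of monomials $\kappa^l\prod_{i=1}^kw^{(j_i)}$ with $l+k+\sum j_i=n$ and $l\le k-1$.
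\end{lemma}

\begin{proof}
Let $m=\kappa+w$, so that $m'+m^2=u-E$. Then
\[ (\partial+2m)\partial(mA-\tfrac12A')=-\tfrac12A'''+2(u-E)A'+u'A, \]
and by \eqref{eq:lenard} the right hand side telescopes to $\partial P_N$. Clearly $G_N$ has weight $n$ if $\kappa$ has weight $1$, and $G_N(0,\kappa)=0$. Let $d$ be the largest value of $l-k$ in $G_N$, and let $G$ be the corresponding part. The part of the left hand side of \eqref{eq:intertwine} with $l-k=d+1$ is $2\kappa\,\partial G\ne0$. On the right hand side $l\le k$. Hence $d\le-1$.
\end{proof}

\subsection{Calculus estimates in Sobolev spaces}\label{sub:calculus}

\begin{lemma}
Let $D=j_1+\dots+j_k$. If $k\ge2$ and $D+\frac{k-2}2\le2r$, then
\begin{equation}\label{eq:multi} \Big|\int\prod_{i=1}^kf_i^{(j_i)}dx\Big|\lesssim\sum_{a\ne b}\|f_a\|_{H^r}\|f_b\|_{H^r}\prod_{i\ne a,b}\|f_i\|_{L^2}. \end{equation}
If $k\ge1$ and $D+\frac{k-1}2\le N$, then
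\begin{equation}\label{eq:product} \Big\|\prod_{i=1}^kf_i^{(j_i)}\Big\|_{L^2}\lesssim\sum_a\|f_a\|_{H^N}\prod_{i\ne a}\|f_i\|_{L^2}. \end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:multi} we decompose all factors dyadically. The integral vanishes unless the two highest frequencies are comparable, say to $\nu$. We put these two factors in $L^2$ and the others in $L^\infty$. By Bernstein's inequality each of the others, summed over its frequency, contributes $\nu^{j_i+1/2}\|f_i\|_{L^2}$. We sum over $\nu$ by the Cauchy-Schwarz inequality.

For \eqref{eq:product} we put one factor in $L^2$ and the others in $L^\infty$. We use $\|f\|_{L^\infty}^2\le\|f\|_{L^2}\|f'\|_{L^2}$ and interpolate. This gives $\prod\|f_i\|_{L^2}^{1-\theta_i}\|f_i\|_{H^N}^{\theta_i}$ with $N\sum\theta_i=D+\frac{k-1}2\le N$.
\end{proof}

By \eqref{eq:leibniz}, estimate \eqref{eq:multi} remains true with a test function $\phi$ in the integral, at the price of a factor $\|\phi\|_{C^p}$ for some $p$. It applies
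\begin{itemize}
\item to the quadratic monomials of $P_N(V')$ with $r=N$,
\item to its monomials with $k\ge3$ factors with $r=N-\frac14$,
\item to the nonlinear monomials of $G_N$ with $r=N-\frac12$.
\end{itemize}
We define $P_N$ and $G_N$ as distributions by localization and continuous extension. Then $u\mapsto\langle P_N(u),\phi\rangle$ is continuous from the space \eqref{eq:weak} to $L^1(0,T)$. In particular a weak solution has a representative which is continuous on $[0,T]$ with values in distributions. We always use it.

Let $[V]_d$ be the sum of the absolute values of all monomials in $V$ of weight at most $d$, including the monomial $1$. If $\|V\|_{L^2}\lesssim1$ and $h$ is supported in $[-1,1]$, then \eqref{eq:product} gives
\begin{equation}\label{eq:tame}
|h^{(j)}|\le[V]_{j+1}\ \ (0\le j\le N)\quad\Longrightarrow\quad\|h\|_{L^2}\lesssim1,\quad\|h\|_{H^N}\lesssim1+\|V\|_{H^N}.
\end{equation}

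\section{Analytic properties of the Miura map and the Lax pair}\label{sec:miura}

\subsection{Proof of Proposition \ref{prop:miura}}

The operator $S=(\partial+2\kappa)^{-1}$ is the convolution with a kernel bounded by $e^{-2\eta|\kappa||x|}$. Its norm is therefore $O(|\kappa|^{-1})$ on $L^2_\ul$ and $O(|\kappa|^{-1/2})$ from $L^1_\ul$ to $L^2_\ul$. Writing $u=f+g'$ with $f,g\in L^2_\ul$, we have $Su=Sf+g-2\kappa Sg$. So $S$ is uniformly bounded from $H^{-1}_\ul$ to $L^2_\ul$. For large $\kappa_0$ the map $w\mapsto S(u-w^2)$ is a contraction on a fixed ball of $L^2_\ul$. Its fixed point $w(\kappa,u)$ is a Lipschitz function of $u$. We also choose $\kappa_0$ so large that any $w_1,w_2$ in this ball satisfy
\begin{equation}\label{eq:kernel} \Big|\exp\Big(-\int_y^x(2\kappa+w_1+w_2)\Big)\Big|\lesssim e^{-|x-y|}\qquad\text{if }(x-y)\real\kappa\ge0 . \end{equation}

Let $\chi_1,\chi_2\in C_c^\infty(-4,4)$ with $\chi_2=1$ on the support of $\chi_1$. Then
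\[ (\partial+2\kappa)(\chi_1w)=\chi_1u+\chi_1'\chi_2w-\chi_1(\chi_2w)^2 . \]
We have $|i\xi+2\kappa|\gtrsim|\xi|+|\kappa|$. A dyadic decomposition and Bernstein's inequality give $\|f^2\|_{H^a}\lesssim\|f\|_{L^2}\|f\|_{H^{(a+3/4)_+}}$. Hence
\[ \|\chi_1w\|_{H^{a+1}}+|\kappa|\|\chi_1w\|_{H^a}\lesssim\|\chi_1u\|_{H^a}+\|\chi_2w\|_{H^{(a+3/4)_+}} . \]
We apply this for $a=-1,-\frac34,-\frac12,\dots,N-1$ with shrinking cutoffs, all equal to $1$ on $[-3,3]$. For the last cutoff $\chi_1$ both functions
\[ f=\chi_1w\qquad\text{and}\qquad f=(1+\partial)^{-1}(\kappa\chi_1w) \]
satisfy $\|f\|_{L^2}\lesssim1$ and $\|f\|_{H^N}\lesssim1+\|u\|_{H^{N-1}(-4,4)}$. This proves \eqref{eq:wbound}.

In a monomial of $G_N$ we have $l\le k-1$ by Lemma \ref{lem:G}. So we can attach each $\kappa$ to a different factor and write $\kappa\chi_1w=(1+\partial)f$. This gives products of $k$ of the functions $f$ with at most $n-k$ derivatives in total, and without $\kappa$. The linear term is bounded by $\|\chi_1w\|_{L^2}$, and the others are bounded by \eqref{eq:multi}. This proves \eqref{eq:Gbound}. \qed

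\subsection{Proof of Proposition \ref{prop:transport}}

In this proof the exponent $p=p(N)$ may increase from line to line. With $z=y'-Vy$, the equation $y''=(u-E)y$ on $(-5,5)$ is equivalent to
\begin{equation}\label{eq:system} y'=Vy+z,\qquad z'=-(V^2+E)y-Vz . \end{equation}
The coefficients are integrable. Hence solutions with given values of $(y,z)$ at $x=0$ are entire in $E$, and for $|E|<\rho$ they grow at most by a factor $e^{C\rho}$ on $[-1,1]$. Let $y_1,y_2$ be the solutions at $t=0$ with the values $(1,0)$ and $(0,1)$.

Let $|E|<\rho$ and $d=c\rho^{-1/2}$ with a small constant $c$. For $Y=(y,dz)$, the system \eqref{eq:system} differs from $Y_1'=Y_2/d$, $Y_2'=0$ by a matrix whose norm in $L^1(-d,d)$ is $O(d^{1/2}+d^2\rho)=O(c^{1/2})$. Therefore $|Y|\lesssim|Y(0)|$ on $[-d,d]$, and
\[ \ell(y):=\Big(\int y\varphi_d\,dx,\ -d\int y\varphi_d'\,dx\Big)=Y(0)+O(c^{1/2}|Y(0)|). \]
For small $c$ the map $Y(0)\mapsto\ell(y)$ has a uniformly bounded inverse, which is holomorphic in $E$. In particular $\ell$ restricts to an isomorphism $\ell_t:\cS(t,E)\to\C^2$.

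By induction on \eqref{eq:system}, $y^{(j)}=a_jy+b_jz$. Here $a_j$ and $b_j$ are polynomials in $E$ and the derivatives of $V$, of weight at most $j$ and $j-1$ in $V$. Let $\phi$ be $\varphi_d$ or $-d\varphi_d'$, and let $h=\frac32\phi y'+\frac12\phi'y$. Then
\[ |h^{(j)}|\lesssim\rho^p|\ell(y)|\,[V]_{j+1},\qquad 0\le j\le N. \]
A monomial of $A$ with $k$ factors carries at most $2N-k$ derivatives of $V$. We use \eqref{eq:tame}, and \eqref{eq:multi} with $r=N$ and with $h$ as an additional factor. For almost every $t$ this gives
\[ |\langle A,h\rangle|\lesssim\rho^p\omega(t)|\ell(y)| . \]

The two pairings define a matrix $\mathcal A(t,E)$ acting on $\ell(y)$. It is measurable in $t$, holomorphic in $E$, and bounded by $C\rho^p\omega(t)$. The solution of $\mathcal U_t=\mathcal A\,\mathcal U$, $\mathcal U(0)=1$, is holomorphic in $|E|<\rho$ and bounded by $\exp(C\bar\omega\rho^p)$. By \eqref{eq:laxweak} every solution of the Lax pair satisfies $\frac d{dt}\ell(\psi)=\mathcal A\,\ell(\psi)$. Thus $\cT_\rho=\ell_t^{-1}\,\mathcal U\,\ell_0$ has both properties. \qed

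\section{Regularity of weak solutions and smoothing}\label{sec:smoothing}

\subsection{Growth of the local norms}

We have assumed no uniform bound on the local norms $\omega_k$. The sign of $c_0$ in Lemma \ref{lem:structure} provides a substitute.

\begin{lemma}\label{lem:growth}
There is $C$, depending on $u$, such that $\int_0^T\omega_k\,dt\le C(1+|k|)$.
\end{lemma}

\begin{proof}
Let $f(r)=\int_0^T\|u\|^2_{H^{N-1}(k-r,k+r)}dt$, which is finite. Let $6\le r<r'\le7$ and $d=r'-r$. Let $\phi\ge0$ be a standard cutoff which equals $1$ on $[-r,r]$ and vanishes for $|x|\ge r+d/2$. The function $\phi(\cdot-k)-\phi$ has a primitive supported in an interval of length $|k|+14$. We test \eqref{eq:kdv} with this primitive and use the bound in $H^{-1}_\ul$. For some $p$ we obtain
\[ \int_0^T\langle P_N(u),\phi(\cdot-k)\rangle\,dt\le Cd^{-p}(1+|k|). \]
By Lemma \ref{lem:structure} the integrand is $n\int\phi(x-k)(u^{(N-1)})^2dx$ plus a remainder. The remainder consists of the linear term, the quadratic terms with $j\ge1$, and the monomials with at least three factors. We express them by a primitive of $u$ cut off to $(k-r',k+r')$. By the Cauchy-Schwarz inequality, \eqref{eq:multi} with index $N-\frac14$, and interpolation, they are bounded by
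\[ Cd^{-p}\big(1+\|u\|_{H^{N-1}(k-r',k+r')}\big)^{2-\frac1{2N}} . \]
With a larger $p$, Young's inequality gives $f(r)\le\frac12f(r')+Cd^{-p}(1+|k|)$. We iterate along $r_i=7-\tau^i$ with $\tau^p=\frac23$, and obtain $f(6)\le C(1+|k|)$.
\end{proof}

\subsection{Linear estimates with integrable forcing}

A force of size $b$ in $L^1_{t,x}$ can create a wave of frequency $\nu$ with $L^2$ norm $\nu^{1/2}b$. The point of \eqref{eq:L4} below is that only $\nu^{1/4}b$ enters if the solution is small at both ends of the time interval.

\begin{lemma}\label{lem:linear}
Let $\nu\ge2$, and let $v_t=\Lambda v+g_1+g_2$ on $I\times\R$, where $I=[t_0,t_1]$. Assume that all three functions have frequencies in $\nu/2\le|\xi|\le2\nu$. Let
\[ a=\|v(t_0)\|_{L^2}+\|v(t_1)\|_{L^2}+\|g_2\|_{L^1_tL^2_x},\qquad b=\|g_1\|_{L^1_{t,x}} . \]
Then, for every interval $J$ of length $12$,
\begin{align}
\nu^{2N}\|v\|^2_{L^4_xL^2_t(I)}&\lesssim a^2+\nu^{1/2}b^2+\nu^{2N}\|v\|^2_{L^2(I\times\R)},\label{eq:L4}\\
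\|v\|_{L^2_x(J)L^\infty_t(I)}&\lesssim\nu^{1/4}a+(\nu\log\nu)^{1/2}b .\label{eq:max}
\end{align}
\end{lemma}

\begin{proof}
Let $\beta\in C_c^\infty(\R\setminus\{0\})$ be real and equal to $1$ for $\frac12\le|\xi|\le2$, and let
\[ k_\nu(t,x)=\frac1{2\pi}\int e^{i(x\xi+t\xi^n)}\beta(\xi/\nu)\,d\xi=\nu\,k_1(\nu^nt,\nu x). \]
Van der Corput's lemma and integration by parts give
\begin{equation}\label{eq:k}
|k_1(t,x)|\lesssim(1+|x|)^{-1/2},\qquad |k_1(t,x)|\lesssim(1+|x|+|t|)^{-2}\quad\text{if }tx\ge0 .
\end{equation}
This holds for any amplitude in $C_c^\infty(\R\setminus\{0\})$. Thus $\sup_t|k_\nu|\lesssim\min\{\nu,(\nu/|x|)^{1/2}\}$. On intervals of bounded length this function has $L^1$ norm $O(\nu^{1/2})$ and $L^2$ norm $O((\nu\log\nu)^{1/2})$. By $TT^*$ and Schur's test the first bound gives $\|e^{t\Lambda}f\|_{L^2_x(J)L^\infty_t}\lesssim\nu^{1/4}\|f\|_{L^2}$ at frequency $\nu$. In Duhamel's formula this controls the data and $g_2$, and the second bound controls $g_1$. This proves \eqref{eq:max}.

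Let $q(x)=\nu^{2N}\int_I|v|^2dt$. We claim that
\begin{equation}\label{eq:claim} q\le Ca^2+B,\qquad B\ge0,\qquad\|B\|_{L^2}\lesssim\nu^{1/2}b^2 . \end{equation}
Then $q\le\min\{q,Ca^2\}+B$, so $\|q\|_{L^2}\lesssim a\|q\|_{L^1}^{1/2}+\|B\|_{L^2}$, which gives \eqref{eq:L4}.

The claim is scale invariant, so we take $\nu=1$. The substitution $\tau=\xi^n$ and Plancherel's theorem give $\|e^{t\Lambda}f\|_{L^\infty_xL^2_t}\lesssim\|f\|_{L^2}$. This settles the contributions of $v(t_0)$ and $g_2$. We extend $g_1$ by zero and are left with
\[ Z(t)=\int_{-\infty}^te^{(t-t')\Lambda}g_1(t')\,dt',\qquad\|Z(t_1)\|_{L^2}\le a . \]
Since waves travel to the left, we compare $Z$ with the first of the two functions
\[ Z_\pm(t,x)=\iint_{\pm(y-x)>0}k_1(t-t',x-y)\,g_1(t',y)\,dy\,dt' . \]
The difference $Z-Z_+$ is the convolution of $g_1$ with $k_1\cdot(1_{t>0}-1_{x<0})$. This kernel is supported in $tx\ge0$, so it lies in $L^4_xL^2_t$ by \eqref{eq:k}. Hence $\|Z-Z_+\|_{L^4_xL^2_t}\lesssim b$.

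Next, $Z_++Z_-=e^{(t-t_1)\Lambda}Z(t_1)$. Expanding the square of its norm in $L^2_t(\R)$ we get
\[ \|Z_+(\cdot,x)\|_{L^2_t}^2\le Ca^2+2\big|\big(Z_+(\cdot,x),Z_-(\cdot,x)\big)_{L^2_t}\big| . \]
By Plancherel's theorem the inner product of $k_1(\cdot-t',x-y)$ and $k_1(\cdot-t'',x-y')$ is
\[ \frac1{2\pi}\int e^{i((y'-y)\xi+(t''-t')\xi^n)}\frac{\beta(\xi)^2}{n\xi^{2N}}\,d\xi=O(|y-y'|^{-1/2}). \]
With $\gamma(y)=\|g_1(\cdot,y)\|_{L^1_t}$, the cross term is therefore bounded by a multiple of
\[ \iint 1_{y'<x<y}\,|y-y'|^{-1/2}\gamma(y)\gamma(y')\,dy\,dy' . \]
By Minkowski's inequality the $L^2_x$ norm of this function is at most $b^2$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cubic}}

Let $\sigma=1+s=\frac14+\delta$.

\noindent{\bf Step 1: The equation for $V_\nu$.} Since $W_t=P_N(u)-\langle P_N(u),\varphi\rangle$, we have
\begin{equation}\label{eq:Veq} V_t-\Lambda V=[\chi,\Lambda]W+\chi F(u)-\chi\langle P_N(u),\varphi\rangle . \end{equation}
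By \eqref{eq:leibniz} there are finitely many $\chi_i\in C_c^\infty(-6,6)$, including $\chi$, with the following properties. The commutator is a sum of terms $\partial^j(\chi_iW)$ with $j\le2N$. The term $\chi F(u)$ is a linear combination of products of $k\ge2$ factors $\partial^j(\chi_iu)$, with at most $2N+2-2k$ derivatives in total. Let
\[ e_\nu(t)=\sum_i\ \sum_{\nu/8\le\nu'\le8\nu}\Big(\|(\chi_iW)_{\nu'}\|_{L^2}+\nu^{-1}\|(\chi_iu)_{\nu'}\|_{L^2}\Big). \]
Then $e_\nu\lesssim\nu^{-\sigma}$ and $\sum_\nu\nu^{2N}e_\nu^2\lesssim\omega$. We claim that $\partial_tV_\nu=\Lambda V_\nu+g_1+g_2$ with
\begin{equation}\label{eq:forces} \|g_1(t)\|_{L^1}\lesssim\omega+\nu^{2N-\sigma}e_\nu,\qquad\|g_2(t)\|_{L^2}\lesssim\nu^{2N}e_\nu . \end{equation}

The commutator gives $g_2$, and the last term of \eqref{eq:Veq} is $O(\omega)$ in $L^1$. We decompose the factors of a product into frequencies $\nu_1\ge\nu_2\ge\dots\ge\nu_k$. We put the first two in $L^2$ and the others in $L^\infty$, where each costs $\nu_i^{1/2-s}\le\nu_i^2$ in addition to its derivatives. If $\nu_1\sim\nu_2$, the sum of these terms is bounded by $\sum_{\nu_1}\nu_1^{2N}e_{\nu_1}^2\lesssim\omega$. If $\nu_1\gg\nu_2$, only $\nu/8\le\nu_1\le8\nu$ contributes. The second factor then costs $\nu_2^{1-\sigma}$, and the sum is bounded by $\nu^{2N-2}\cdot\nu e_\nu\cdot\nu^{1-\sigma}$. This proves \eqref{eq:forces}.

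\noindent{\bf Step 2: The time intervals.} For $\nu\ge2$ consider the measure
\[ dm_\nu=\big(\nu^{2N}+\nu^{\frac12+\delta}\omega(t)\big)\,dt . \]
Let $\cI_\nu$ be the partition of $[0,T]$ into consecutive intervals of measure $1$, where the last one may have smaller measure. On $I\in\cI_\nu$, \eqref{eq:forces} gives $a\lesssim\nu^{-\frac14-\delta}$ and $b\lesssim\nu^{-\frac12-\delta}$ in Lemma \ref{lem:linear}. Hence, uniformly in $J$,
\begin{equation}\label{eq:low} \sup_{I\in\cI_\nu}\|V_\nu\|_{L^2_x(J)L^\infty_t(I)}\lesssim\nu^{-\delta/2}. \end{equation}

In each $I\in\cI_\nu$ of measure $1$ choose a time at which $e_\nu^2\le\int_Ie_\nu^2\,dm_\nu$. Together with $0$ and $T$, these times $t_i$ define a second partition $\cI'_\nu$ into intervals of measure at most $2$. Since $\nu^{\frac12+\delta}e_\nu^2\lesssim\nu^{-\delta}$,
\[ \sum_i\|V_\nu(t_i)\|_{L^2}^2\lesssim c_\nu:=\nu^{2N}\int_0^Te_\nu^2\,dt+\nu^{-\delta}\bar\omega,\qquad\sum_\nu c_\nu\lesssim\bar\omega . \]
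For $I\in\cI_\nu'$ we have $|I|\le2\nu^{-2N}$ and $\int_I\omega\le2\nu^{-\frac12-\delta}$. By \eqref{eq:forces}, the Cauchy-Schwarz inequality and $2\sigma\ge\frac12$, the norms over $I$ satisfy
\[ \|g_2\|^2_{L^1_tL^2_x}+\nu^{1/2}\|g_1\|^2_{L^1_{t,x}}\lesssim\nu^{2N}\int_Ie_\nu^2\,dt+\nu^{-\delta}\int_I\omega\,dt . \]
Now \eqref{eq:L4} yields
\begin{equation}\label{eq:sum} \sum_{I\in\cI'_\nu}\nu^{2N}\|V_\nu\|^2_{L^4_xL^2_t(I)}\lesssim c_\nu . \end{equation}

\noindent{\bf Step 3: Summation.} The estimates \eqref{eq:low} and \eqref{eq:sum} are invariant under translations in $x$, so applying $\partial^j$ to $V_\nu$ costs a factor $\nu^j$. Let $2\le\mu\le\nu$. Since $m_\mu\le m_\nu$, an interval of $\cI'_\nu$ meets at most four intervals of $\cI_\mu$. So \eqref{eq:sum} also holds with $\cI_\mu$ in place of $\cI'_\nu$.

The Littlewood-Paley inequality for Hilbert space valued functions and Minkowski's inequality give $\|\sum f_\nu\|^2_{L^4_xL^2_t}\lesssim\sum\|f_\nu\|^2_{L^4_xL^2_t}$. Hence, for $0\le j\le N$,
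\begin{equation}\label{eq:high} \sum_{I\in\cI_\mu}\|V^{(j)}_{\ge\mu}\|^2_{L^4_xL^2_t(I)}\lesssim\mu^{2(j-N)}\bar\omega, \end{equation}
and the same holds for $V_{>\mu}$.

We decompose the product in the proposition according to its lowest frequency $\mu>\lambda$. For each $\mu$ there are three terms. Each has one factor $V_\mu$ and two factors $V_{\ge\mu}$ or $V_{>\mu}$. We apply H\"older's inequality on each $I\in\cI_\mu$ and sum with \eqref{eq:low} and \eqref{eq:high}. Every term is bounded by $\mu^{j_1+j_2+j_3-2N-\delta/2}\bar\omega=\mu^{-\delta/2}\bar\omega$. Summing over $\mu>\lambda$ completes the proof. \qed

\section{Weak solutions of the Gardner hierarchy}\label{sec:gardner}

\subsection{The commutator}

The mollified solution satisfies
\[ u^\eps_t=\partial P_N(u^\eps)+\partial R_\eps,\qquad R_\eps=F(u)^\eps-F(u^\eps). \]

\begin{lemma}\label{lem:commutator}
Let $h=h_\eps(t,x)$ be supported in $|x|\le1$, with $|h^{(j)}|\le[V^\eps]_{j+1}$ for $0\le j\le N$. Then
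\[ \int_0^T|\langle R_\eps,h\rangle|\,dt\lesssim\bar\omega,\qquad\lim_{\eps\to0}\int_0^T|\langle R_\eps,h\rangle|\,dt=0 . \]
\end{lemma}

\begin{proof}
By \eqref{eq:tame}, $\|h\|_{L^2}\lesssim1$ and $\|h\|^2_{H^N}\lesssim\omega$. We write
\[ \langle R_\eps,h\rangle=\langle F(\partial V),h^\eps\rangle-\langle F(\partial V^\eps),h\rangle . \]
For a monomial with $k\ge3$ factors we count $h$ as an additional factor. Since $2N+2-k+\frac{k-1}2\le2N$, \eqref{eq:multi} applies with $r=N$, and these terms are $O(\omega)$.

By Lemma \ref{lem:structure} the quadratic terms are multiples of $\int V^{(N)}V^{(N-j)}h^{(j)}dx$, $0\le j\le N-1$, with some of the factors mollified. Here $\|h^{(j)}\|_{L^\infty}\lesssim\|h\|_{H^N}$. It follows that $V\mapsto F(\partial V)$ is continuous from $H^N$ to $H^{-N}$. Hence $\langle R_\eps,h\rangle\to0$ for almost every $t$.

To dominate the quadratic terms we replace $|h^{(j)}|$ by $[V^\eps]_{j+1}$ and write every mollification as an average of translations. Consider a monomial of $[V]_{j+1}$ other than $V^{(j)}$. It has at least two factors, or its weight is at most $j$. By \eqref{eq:product} its product with $V^{(N-j)}$ is $O(\omega^{1/2})$ in $L^2$, also if the factors are translated. Therefore
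\[ |\langle R_\eps,h\rangle|\lesssim\omega+\sum_{j=0}^{N-1}\int\!\!\int_{-2}^2\big|V^{(N)}(x-y_1)V^{(N-j)}(x-y_2)V^{(j)}(x-y_3)\big|\,dx\,d\pi_\eps(y), \]
where $\pi_\eps$ is a probability measure on $\R^3$ which does not depend on $t$.

We split $V=V_{\le\lambda}+V_{>\lambda}$. By Bernstein's inequality the terms with a factor $V_{\le\lambda}$ are at most $C_\lambda\omega$. Proposition \ref{prop:cubic} applies to the remaining term. Thus
\[ \int_0^T|\langle R_\eps,h\rangle|\,dt\le\int_0^T\min\{|\langle R_\eps,h\rangle|,C_\lambda\omega\}\,dt+C\lambda^{-\delta/2}\bar\omega . \]
The choice $\lambda=1$ gives the bound. For the limit we let $\eps\to0$, using dominated convergence, and then $\lambda\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gardner}}

Here $\kappa$ is fixed, and constants may depend on it. We assume $\real\kappa>0$. In the other case the first order equations below are integrated in the opposite direction.

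\noindent{\bf Step 1: The approximate equation.} Let $w_\eps=w(\kappa,u^\eps)$. This function and all its $x$ derivatives are bounded. The difference $w_\eps(t)-w_\eps(t')$ is the bounded solution of
\[ \big(\partial+2\kappa+w_\eps(t)+w_\eps(t')\big)\big(w_\eps(t)-w_\eps(t')\big)=u^\eps(t)-u^\eps(t'). \]
Moreover $|u^\eps_t|+|R_\eps|+|\partial R_\eps|\le C_\eps\omega_k(t)$ for $|x-k|\le1$. By \eqref{eq:kernel} and Lemma \ref{lem:growth}, $w_\eps$ is absolutely continuous in $t$, and
\[ \partial_tw_\eps(x)=\int_{-\infty}^xe^{-2\int_y^x(\kappa+w_\eps)}\,u^\eps_t(y)\,dy . \]
By \eqref{eq:intertwine} the same integral operator maps $\partial P_N(u^\eps)$ to $\partial G_N(w_\eps,\kappa)$. So, for $\phi\in C_c^\infty(-1,1)$ and almost every $t$,
\begin{equation}\label{eq:approx}
\begin{gathered}
\frac d{dt}\int w_\eps\phi\,dx+\int G_N(w_\eps,\kappa)\phi'\,dx=-\int R_\eps f'\,dy,\\
f(y)=\int_y^\infty e^{-2\int_y^x(\kappa+w_\eps)}\phi(x)\,dx .
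\end{gathered}
\end{equation}

\noindent{\bf Step 2: The limit.} From \eqref{eq:kernel} and $f'=2(\kappa+w_\eps)f-\phi$ we get $|f^{(j)}|\lesssim e^{-|y|}[w_\eps]_j$. On $(-2,2)$ we have
\[ (w_\eps-V^\eps)'=-2\kappa w_\eps-w_\eps^2 . \]
The right hand side is bounded in $L^1$ and $w_\eps-V^\eps$ is bounded in $L^2$, so $|w_\eps-V^\eps|\lesssim1$ there. Differentiating this identity we obtain $[w_\eps]_j\lesssim[V^\eps]_j$ on $(-2,2)$ by induction.

Choose $\chi_0\in C_c^\infty(-1,1)$ with $\sum_k\chi_0(\cdot-k)=1$. After translating $k$ to the origin, the function $e^{|k|}\chi_0(\cdot-k)f'$ satisfies the hypothesis of Lemma \ref{lem:commutator}, up to a constant independent of $k$ and $\eps$. By that lemma and Lemma \ref{lem:growth}, the $k$th piece of $\int R_\eps f'dy$ tends to $0$ in $L^1(0,T)$, and its norm is at most $Ce^{-|k|}(1+|k|)$. Hence the right hand side of \eqref{eq:approx} tends to $0$ in $L^1(0,T)$.

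Since $\|u^\eps-u\|_{H^{-1}_\ul}\lesssim\eps^{1/4}$, we have $w_\eps\to w$ in $L^2_\ul$, uniformly in $t$. In particular $w\in C([0,T];L^2_\loc)$. By \eqref{eq:wbound} and interpolation, $w_\eps\to w$ also in $L^2((0,T);H^{N-1/2}(-3,3))$. By Subsection \ref{sub:calculus} we may pass to the limit in \eqref{eq:approx}. This gives $w_t=\partial G_N(w,\kappa)$ for $|x|<1$, and by translation invariance everywhere.

\noindent{\bf Step 3: The Lax pair.} By \eqref{eq:miura}, $\psi(t)\in\cS(t,-\kappa^2)$ for every $t$. The distribution $\Omega_t-G_N$ is independent of $x$, and its pairing with $\varphi$ vanishes. So $\Omega_t=G_N$. Let $\phi\in C_c^\infty(-1,1)$ and $h=\phi\exp(\kappa x+\kappa(4E)^Nt+\Omega^\eps)$. Then
\[ \frac d{dt}\int h\,dx=\kappa(4E)^N\int h\,dx+\langle G_N(w,\kappa),h^\eps\rangle . \]
As $\eps\to0$, $h^\eps\to\phi\psi$ uniformly, and in $H^N$ for almost every $t$. We have $|h^{(j)}|\lesssim[w^\eps]_j$, hence $\|h\|_{L^2}\lesssim1$ and $\|h\|^2_{H^N}\lesssim\omega$. Since $n-k+\frac{k-1}2\le2N$ for $k\ge1$, \eqref{eq:multi} bounds the last pairing by $C\omega$. By dominated convergence $\int\psi\phi\,dx$ is absolutely continuous, with derivative $\langle G_N+\kappa(4E)^N,\phi\psi\rangle$.

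For smooth $w$ this equals the right hand side of \eqref{eq:laxweak}, by \eqref{eq:G}. Both expressions are continuous in $w\in H^N(-3,3)$, so they agree for almost every $t$. \qed

\section{Wave packets and subsolutions}\label{sec:packets}

We prove Proposition \ref{prop:box}. The scaling $W\mapsto\lambda W(\lambda^nt,\lambda x)$ multiplies $\cR$ by $\lambda^{n+1}$. It preserves $\rho|Q|$ and $\|U^{(N)}\|_{L^2(Q)}$. Since $\eps$ is arbitrary we may assume $Q=I\times(-2,2)$.

Fix $b\in C_c^\infty(-2,2)$ with $0\le b\le1$, $b=1$ on $[-1,1]$, and $|b^{(j)}|\lesssim b^{3/4}$ for $j\le n$. A high power of a standard cutoff has these properties. For $0\le r\in C_c^\infty(I\times(0,1))$ and $\gamma\ge0$ let
\[ \cB_\gamma r(t,x)=r(t,x)+r(t,x+1)+\gamma\,b(x)\int r(t,x')\,dx' . \]
This is the part of the residual which we allow a perturbation to use. The first term creates wave packets in $(0,1)$, and the second removes them in $(-1,0)$. The third compensates for the errors along their path.

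\subsection{One frequency}

The next lemma shows that the first two terms can be returned with almost no loss of mass.

\begin{lemma}\label{lem:stage}
There is $C_0=C_0(N)\ge1$ with the following property. Let $W$ be smooth near $\overline Q$, let $r\ne0$ be as above, and let $0<\alpha\le1$, $\gamma\ge C_0\alpha$ and $0<\eta\le\frac12$. Then there are $U\in C_c^\infty(Q)$ and $0\le\tilde r\in C_c^\infty(I\times(0,1))$ such that
\begin{gather}
\cR(W+U)-\cB_{\gamma-C_0\alpha}\tilde r\ge\cR(W)-\cB_\gamma r-\eta\quad\text{on }Q,\label{eq:s1}\\
(1-\eta)\|r\|_{L^1}\le\|\tilde r\|_{L^1}\le\|r\|_{L^1},\label{eq:s2}\\
\|U\|_{L^\infty_tL^2}\le\eta,\qquad\|U\|^2_{L^\infty_tH^{1/4}}\le C_0\alpha^{3/2},\label{eq:s3}\\
C_0^{-1}\alpha\|r\|_{L^1}\le\|U^{(N)}\|^2_{L^2(Q)}\le C_0\alpha\|r\|_{L^1}.\label{eq:s4}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 0: Reduction.} Losing an arbitrarily small part of its integral, we can bound $r$ from below by a finite sum of products $\zeta(t)q(x)$ with disjoint time supports. Here $0\le q\in C_c^\infty(0,1)$, and $\zeta\in C_c^\infty(I)$ satisfies $0\le\zeta\le1$ and $\int\zeta^2\ge\frac12\int\zeta$. The functions $U$ and $\tilde r$ constructed below vanish where $\zeta$ does. Since $\cB_\gamma$ is linear and monotone, it suffices to treat $r=\zeta(t)q(x)$. Let $M=\int q>0$.

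\noindent{\bf Step 1: The perturbation.} Fix an integer $L>2/\eta$. Let $\nu$ be a large odd multiple of $\pi$. The symbols $O$ and $o$ refer to $\nu\to\infty$ with all other data fixed, and they are uniform on $Q$. The letter $C$ denotes constants which depend only on $N$. Let
\[ c=n\nu^{2N},\quad\ell=(\alpha\nu)^{-1/2},\quad p=\Big\lceil\frac{c\alpha L\ell}M\Big\rceil,\quad\theta=\nu x+\nu^nt,\quad y=x+ct . \]
With $j$ running over $p\Z+\{0,\dots,L-1\}$ we define the $p$-periodic functions
\[ X(y)=\sum_j\varphi\Big(\frac{y-j}\ell\Big),\qquad Y(y)=\sum_jb\Big(\frac{y-j}\ell\Big). \]
Their mean values $\overline X=L\ell/p$ and $\overline Y$ satisfy
\begin{equation}\label{eq:means} c\alpha\overline X\le M,\qquad c\alpha\overline X\to M,\qquad\overline Y\le4\overline X . \end{equation}
The periodic primitives $S_X$ and $S_Y$ of $X-\overline X$ and $Y-\overline Y$ which vanish at $0$ are $O(\ell)$.

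Define $B\in C_c^\infty(-1,1)$ by $MB'(x)=q(x+1)-q(x)$. Then $0\le B\le1$, and $B(x)+B(x-1)=1$ on $[0,1]$. Hence $\frac12\le\int B^2\le1$. Let $\gamma'=\gamma-C_0\alpha$. We set $U=U_0+Z$, where
\begin{align*}
U_0&=\alpha\,\zeta(t)B(x)X(y)\cos\theta,\\
Z&=\zeta(t)\Big[\frac\alpha M\big(q(x)+q(x+1)\big)S_X(y)+C_1\alpha^2b(x)S_Y(y)\\
&\hspace{4cm}+\gamma'b(x)\frac\alpha M\int q(x')S_X(x'+ct)\,dx'\Big].
\end{align*}
The constant $C_1=C_1(N)$ is chosen in Step 3, and $C_0\ge4C_1$.

Let $\Theta=b(x)Y(y)\in[0,1]$. It equals $1$ on the supports of $BX$ and of $(q(x)+q(x+1))X$. The set $\{\Theta\ne0\}$ has measure $O(\ell)$ at each time, and measure $O(1/c)$ in $Q$. By the choice of $b$ we have, for $1\le j\le n$,
\begin{equation}\label{eq:Z} Z=O(\ell),\qquad\partial_x^jZ=O\big(\zeta\ell+\zeta\ell^{1-j}\Theta^{3/4}\big). \end{equation}
We call a function \emph{negligible} if it is $o(1)(c\zeta\Theta+1)$.

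\noindent{\bf Step 2: The main terms.} For any amplitude $a$,
\[ \big|(\partial_t-\Lambda)(a\cos\theta)-(a_t-ca_x)\cos\theta\big|\le C\sum_{j=2}^n\nu^{n-j}|\partial_x^ja| . \]
Take $a=\alpha\zeta BX$. The term with $j=2$ in which both derivatives fall on $X$ is at most $C\alpha\nu^{2N-1}\ell^{-2}\zeta\Theta\le C\alpha^2c\zeta\Theta$. The other terms on the right are negligible. The term $\alpha\zeta'BX$ is negligible as well, because $|\zeta'|=O(\zeta^{1/2})$ and $\zeta^{1/2}\le c^{-1/2}(c\zeta+1)$. Thus
\begin{equation}\label{eq:U0} (\partial_t-\Lambda)U_0\ge\frac{c\alpha}M\zeta X\big(q(x)-q(x+1)\big)\cos\theta-C\alpha^2c\zeta\Theta \end{equation}
up to negligible terms. By \eqref{eq:means} and $\gamma'+4C_1\alpha\le\gamma$,
\begin{equation}\label{eq:Zt}
\begin{split}
Z_t\ge{}&\frac{c\alpha}M\zeta X\big(q(x)+q(x+1)\big)+\gamma'b\,\frac{c\alpha}M\zeta\int q(x')X(x'+ct)\,dx'\\
&+C_1\alpha^2c\zeta\Theta-\cB_\gamma r-o(1).
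\end{split}
\end{equation}

\noindent{\bf Step 3: The errors.} We have
\[ \cR(W+U)-\cR(W)=(\partial_t-\Lambda)U_0+Z_t-E_1-E_2, \]
where
\[ E_1=P_N(W_x+Z_x)-P_N(W_x),\qquad E_2=F(W_x+U_x)-F(W_x+Z_x). \]
By \eqref{eq:Z}, $E_1=O(\ell+\zeta\ell^{-2N}\Theta^{3/4})$. This is negligible, since $\ell^{-2N}=O(c^{1/2})$ and $(c\Theta)^{3/4}\le c\Theta+1$.

The function $E_2$ is supported where $\Theta=1$. For $j\ge1$,
\[ |\partial_x^jU_0|\le(\alpha+o(1))\zeta\nu^j,\qquad\partial_x^j(W+Z)=O(\nu^{j-1}). \]
A term of $E_2$ with $k$ factors, of which $k_0\ge1$ come from $U_0$, is therefore $O(\zeta\nu^{2N+2-k-(k-k_0)})$. It is negligible unless $k=k_0=2$. In that case it is at most $C\alpha^2c\zeta\Theta$.

We choose $C_1$ so large that $C_1\alpha^2c\zeta\Theta$ absorbs all these errors up to $o(1)$. Adding \eqref{eq:U0} and \eqref{eq:Zt} we obtain
\begin{equation}\label{eq:total}
\begin{split}
\cR(W+U)-\cR(W)+\cB_\gamma r\ge{}&\frac{c\alpha}M\zeta X\big[q(x)(1+\cos\theta)+q(x+1)(1-\cos\theta)\big]\\
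&+\gamma'b\,\frac{c\alpha}M\zeta\int q(x')X(x'+ct)\,dx'-o(1).
\end{split}
\end{equation}

\noindent{\bf Step 4: The function $\tilde r$.} Let $X_-$ be the sum defining $X$ without the terms $j\in p\Z$, and let
\[ \tilde r(t,x)=\frac{c\alpha}M\,\zeta(t)q(x)X_-(y)(1+\cos\theta). \]
We have $X_-(y)\le X(y)$ and $X_-(y+1)\le X(y)$. Moreover $\cos\theta$ changes sign under $x\mapsto x+1$. Hence the first term on the right of \eqref{eq:total} is at least $\tilde r(t,x)+\tilde r(t,x+1)$.

Each integration by parts in $x$ against $\cos\theta$ gains a factor $(\nu\ell)^{-1}=O(\nu^{-1/2})$. So the contribution of $\cos\theta$ to $\int\tilde r\,dx$ is $o(1)$. Therefore the second term on the right of \eqref{eq:total} is at least $\gamma'b\int\tilde r\,dx-o(1)$. This proves \eqref{eq:s1} for large $\nu$.

An integration by parts in $t$ with the periodic primitive of $X_--\overline{X_-}$ gives
\[ c\int\zeta(t)X_-(x+ct)\,dt=c\,\overline{X_-}\int\zeta\,dt+O(\ell). \]
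By \eqref{eq:means}, $\|\tilde r\|_{L^1}\to(1-\frac1L)\|r\|_{L^1}$. This proves \eqref{eq:s2}.

\noindent{\bf Step 5: The norms.} By \eqref{eq:Z} and the size of $\{\Theta\ne0\}$,
\[ \|Z\|^2_{L^\infty_tH^1}=O(\ell),\qquad\|Z^{(N)}\|^2_{L^2(Q)}=O(\ell^2+\ell^{2-2N}/c)=o(1). \]
At each time at most three bumps of $X$ meet the support of $B$. Hence $\|U_0(t)\|^2_{L^2}\le C\alpha^2\ell$, and $\|U_0(t)\|^2_{H^1}\le C\alpha^2\ell\nu^2$ for large $\nu$. Interpolation gives $\|U_0(t)\|^2_{H^{1/4}}\le C\alpha^2\ell\nu^{1/2}=C\alpha^{3/2}$, and \eqref{eq:s3} follows.

Finally, $U_0^{(N)}=\alpha\nu^N\zeta BX\cos(\theta+\frac{N\pi}2)+o(\nu^N)\Theta$. Averaging as in Step 4 we find
\[ \|U_0^{(N)}\|^2_{L^2(Q)}\to\frac{\alpha M}{2n}\int\varphi^2\int B^2\int\zeta^2 . \]
This gives \eqref{eq:s4} if $C_0$ is large enough.
\end{proof}

\subsection{Proof of Proposition \ref{prop:box}}

Choose $r_0\in C_c^\infty(I\times(0,1))$ with $0\le r_0\le\rho/4$ and $\|r_0\|_{L^1}\ge\rho|I|/8$. Then $\cB_1r_0\le\rho/2$. Let $m$ be a large integer, $\alpha=1/(C_0m)$ and $\gamma_k=1-k/m$. For $k=1,\dots,m$ we apply Lemma \ref{lem:stage} to $W+U_1+\dots+U_{k-1}$, $r_{k-1}$ and $\gamma_{k-1}$, with some $\eta_k\le\min\{1,\rho\}/(4m)$. We call the resulting functions $U_k$ and $r_k$, and set $U=\sum U_k$.

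Summing \eqref{eq:s1} over $k$ gives
\[ \cR(W+U)\ge\cR(W)-\cB_1r_0-\rho/4\ge\rho/4 . \]
By \eqref{eq:s2}, $\frac34\|r_0\|_{L^1}\le\|r_k\|_{L^1}\le\|r_0\|_{L^1}$ for all $k$.

The functions $U_1,\dots,U_{k-1}$ are smooth, and they are fixed before $\eta_k$ is chosen. Since $\|U_k\|_{L^\infty_tL^2}\le\eta_k$, we can make their inner products with $U_k$ in $H^{1/4}$ as small as we like, uniformly in $t$. The same holds for the inner products of the $N$th derivatives in $L^2(Q)$. With this choice, \eqref{eq:s3} and \eqref{eq:s4} give
\[ \|U\|^2_{L^\infty_tH^{1/4}}\le2mC_0\alpha^{3/2}\le2m^{-1/2},\qquad\|U^{(N)}\|^2_{L^2(Q)}\sim m\alpha\|r_0\|_{L^1}\sim\rho|Q|, \]
with constants depending only on $N$. We choose $m$ so large that $2m^{-1/2}\le\eps^2$. \qed

\end{document}
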